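\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\NN{\mathcal N}
\def\HH{\mathcal H}
\def\OO{\mathcal O}
\def\Re{\operatorname{Re}}
\def\one{\mathbf 1}
\def\av#1{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title[Gibbs dynamics for the radial NLS on the ball]
{Gibbs dynamics for the radial Schr\"odinger equation on the ball,
beyond the cubic power and in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the radial defocusing equation $i\partial_tu+\Delta u=|u|^\alpha u$ on
the unit ball of $\R^d$, $d\ge3$. By the $L^p$ estimates of Ayache and Tzvetkov
for Gaussian random series, it has a Gibbs measure when $\alpha<4/(d-2)$. For
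every real $0<\alpha<\frac{5}{2(d-2)}$ we construct a global flow preserving this
measure. The flow is the limit of the Galerkin approximations, and it is unique
among random solutions whose laws have bounded densities. In dimension three
this includes the powers $2<\alpha<5/2$, for which the data are supercritical
for scaling. The proof uses no multilinear expansion of the solution. It rests
on Gaussian integration by parts along the nonlinear flow, and on an induction
from high to low frequencies.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}

Let $d\ge3$. We view radial functions on the unit ball of $\R^d$ as functions on
$(0,1)$, with the measure $r^{d-1}dr$. Let $(e_n)_{n\ge1}$ be the orthonormal
basis of radial Dirichlet eigenfunctions, $-\Delta e_n=z_n^2e_n$. For
$u=\sum u_ne_n$ we set $\|u\|_{H^s}^2=\sum z_n^{2s}|u_n|^2$ and
$\Pi_Nu=\sum_{n\le N}u_ne_n$. Let $\mu$ be the law of the random series
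\begin{equation}\label{series}
\sum_{n\ge1}\frac{g_n(\omega)}{z_n}\,e_n ,
\end{equation}
where the $g_n$ are independent, with density $\pi^{-1}e^{-|z|^2}$ on $\C$. This
measure is carried by $H^s$ exactly when $s<1/2$.

Ayache and Tzvetkov \cite{AT} proved that the critical Lebesgue exponent of
\eqref{series} is $2d/(d-2)$. Thus, for $0<\alpha<4/(d-2)$, the Gibbs measure
$$
d\rho=Z^{-1}e^{-U(u)}d\mu,\qquad
U(u)=\frac{2}{\alpha+2}\int_0^1|u|^{\alpha+2}r^{d-1}dr,
$$
is a probability measure equivalent to $\mu$. The purpose of constructing such a
measure is to find a flow that preserves it, for the equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=F(u),\qquad F(u)=|u|^\alpha u,\qquad u|_{r=1}=0 .
\end{equation}
By a solution we mean a continuous curve in $L^2$, with $F(u)\in L^1_{loc}L^1$,
such that
$$
i\dot u_n=z_n^2u_n+\NN_n(u),\qquad
\NN_n(u)=\int_0^1F(u)e_nr^{d-1}dr,\qquad n\ge1 .
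$$
The Galerkin approximation of order $L$ is
\begin{equation}\label{Gal}
i\dot u_n=z_n^2u_n+\one_{n\le L}\,\NN_n(\Pi_Lu).
\end{equation}
Our main result is the following.

\begin{theorem}\label{thm1}
Let $d\ge3$, $0\le s<1/2$ and
\begin{equation}\label{range}
0<\alpha<\frac{5}{2(d-2)} .
\end{equation}
For $\mu$-almost every $u^0$ there is a solution $t\mapsto\Phi_tu^0$ of
\eqref{NLS} in $C(\R;H^s)$, with initial value $u^0$ and measurable in $u^0$,
such that:
\begin{itemize}
\item[(a)] For every $T$, the solutions of \eqref{Gal} with initial value $u^0$
converge to it in $C([-T,T];H^s)$, in $\mu$-measure, as $L\to\infty$.
\item[(b)] Each $\Phi_t$ preserves $\rho$, and $\Phi_{t+t'}=\Phi_t\Phi_{t'}$
almost everywhere, for all $t,t'$.
\item[(c)] If $u$ is any random solution of \eqref{NLS} on $[-T,T]$ such that the
law of $u(t)$ is at most $C_0\mu$ for all $|t|\le T$, then almost surely
$u(t)=\Phi_tu(0)$ for all $|t|\le T$.
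\end{itemize}
\end{theorem}

Theorem \ref{thm1} will be deduced from a comparison with one particular
approximation. For $N$ a power of two, let $U_N$ be the conditional expectation
of $U$ under $\mu$, given $u_1,\dots,u_N$. Let $\Phi^N_t$ be the flow on $\C^N$ of
\begin{equation}\label{trunc}
i\dot u_n=z_n^2u_n+\partial U_N/\partial\bar u_n .
\end{equation}

\begin{theorem}\label{thm2}
Assume \eqref{range}, and fix $C_0$, $T$, $n$ and $t\in[-T,T]$. Let $u$ be a
random solution of \eqref{NLS}, or of \eqref{Gal} with $L\ge N$, whose law at
each time of $[-T,T]$ is at most $C_0\mu$. Then
$$
u_n(t)-\big(\Phi^N_t\Pi_Nu(0)\big)_n\longrightarrow0
$$
in probability as $N\to\infty$, uniformly over all such $u$.
\end{theorem}

\noindent{\bf Remarks}
\begin{itemize}
\item[(a)] On the disc, the radial Gibbs dynamics was constructed by Tzvetkov
\cite{Tz} and by Bourgain and Bulut \cite{BB1}; see also Forlano and Wang
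\cite{FW}. For $d=3$, Bourgain and Bulut \cite{BB2} treated the cubic equation
$\alpha=2$. For that equation, Burq, Camps, Sun and Tzvetkov \cite{BCST} recently
obtained a local theory for series somewhat rougher than \eqref{series}. To our
knowledge, no uniqueness or convergence result was available for $d=3$,
$\alpha>2$, or for $d\ge4$. Compactness arguments as in \cite{BTT} give solutions
but no flow. For the measures with $\alpha\ge4/(d-2)$, see \cite{OTTW}.

\item[(b)] The potential $|u|^\alpha$ has size $r^{-a_0}$, where
$a_0=\alpha(d-2)/2$. Heuristically, a wave of frequency $K$ crosses the origin
$K$ times per unit time, and changes by a relative amount $K^{a_0-2}$ at each
crossing. Estimates based on size therefore stop at $a_0=1$, which is the case
of \cite{BB2}. Theorem \ref{thm1} covers $a_0<5/4$, by exploiting cancellation
between the crossings.

\item[(c)] We do not reach the whole range $a_0<2$ in which $\rho$ is defined,
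and we do not claim that \eqref{range} is sharp. Full square root cancellation in
(b) would suggest the threshold $a_0=3/2$.

\item[(d)] Several ideas are borrowed. The use of invariance inside the local
estimates comes from \cite{BB1,BB2}. The removal of resonant phases by a gauge
transform is in the spirit of \cite{BCST}, and the separation of paired indices
in tensor estimates is as in \cite{DNY}. The final duality argument belongs to
the DiPerna--Lions theory; see \cite{AF}. The new points are the Hamiltonian
extension \eqref{ext} of the linearized equation, and Lemma \ref{decoupling},
which turns a bound on the linearized flow into cancellation along the nonlinear
flow.
\end{itemize}

\section{Proofs of the main results}

Fix $a$ with $\max(a_0,6/5)<a<5/4$, and put
$$
\varepsilon=\tfrac14\big(\tfrac54-a\big),\qquad b=\tfrac12+\delta .
$$
Constants $C$ that appear \emph{in exponents} depend only on $d,\alpha,a$. In
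terms of these, $\delta>0$ is chosen small and a number $Q$ is chosen large.
Implicit constants may depend on $\delta$, on $Q$ and on the order of a moment.
The letters $K,M,N$ denote powers of two, and $P_K=\Pi_K-\Pi_{K/2}$. Sequences
such as $z^2=(z_n^2)$ act diagonally, and $|u|$ is the $\ell^2$ norm. The gradient
of a real function is defined by $Df[w]=2\Re\langle\nabla f,w\rangle$, so that
$\nabla U=\NN$.

\subsection{Properties of the eigenfunctions and of the random series}

Put $\varphi_n=r^{(d-1)/2}e_n$ and $\phi(y)=\sqrt{\pi y}\,J_{(d-2)/2}(y)$. We use
the following classical facts \cite{W}. The function $\phi$ is bounded and
Lipschitz, $\phi(0)=0$, and
\begin{equation}\label{bessel}
\begin{gathered}
\phi(y)=\sqrt2\cos\big(y-(d-1)\tfrac\pi4\big)+O(1/y),\qquad
\varphi_n(r)=(1+O(1/n))\,\phi(z_nr),\\
z_n=\tfrac\pi4(4n+d-3)+O(1/n).
\end{gathered}
\end{equation}
In particular $|\varphi_n(r)|\lesssim\min(1,nr(1-r))$. With
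$\xi_n=r^{-1/2}\varphi_nu_n$ and $\xi=\sum\xi_n$,
$$
\NN_l=\int_0^1r^{\frac12-a_0}F(\xi)\varphi_l\,dr,\qquad
U=\frac2{\alpha+2}\int_0^1r^{1-a_0}|\xi|^{\alpha+2}dr .
$$
Define
$$
\kappa_K^2=\min\Big(1-r,\frac1{Kr}\Big),\qquad p_K=\sqrt r\,\kappa_K^2 .
$$
Then
\begin{equation}\label{var}
\begin{gathered}
\E_\mu\Big|\sum_{n>K}\xi_n\Big|^2\asymp
\E_\mu\Big|\sum_{n>K/2}\xi_n\Big|^2\asymp\kappa_K^2,\\
r^{-1/2}|\varphi_n|\lesssim Kp_K\quad(n\le K),\qquad \sqrt K\,p_K\le\kappa_K .
\end{gathered}
\end{equation}
Only the lower bound needs a comment. Summing the cosines in \eqref{bessel} gives
$\sum_{L<n\le2L}\varphi_n^2=L+O(1/(r(1-r)))$, and we take for $L$ a large
multiple of $\max(K,1/(r(1-r)))$. We shall often use
\begin{equation}\label{ints}
\int_0^1r^{\frac12-a}\kappa_K\lesssim K^{a-\frac32},\qquad
\int_0^1r^{\frac12-a}p_K\lesssim K^{a-2},\qquad
\int_0^1r^{1-a}\kappa_K\lesssim K^{-\frac12}.
\end{equation}

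For $0\le s\le1$ set
$$
\Gamma_{K,s}f(u)=\int f\big(\Pi_{K/2}u+sP_Ku+\sqrt{1-s^2}\,P_Ku'
+(1-\Pi_K)u'\big)\,d\mu(u').
$$
Thus $E_K=\Gamma_{K,1}$ is the conditional expectation given $\Pi_Ku$, and
$\Gamma_{K,0}=E_{K/2}$, with $E_{1/2}=\E_\mu$. Put $\Delta_K=E_K-E_{K/2}$. For a
real sequence $\psi$ let
$$
X_\psi f(u)=Df(u)[i\psi u].
$$
The operators $X_\psi$ commute with each other and with all $\Gamma_{K,s}$, and
$\nabla X_\psi f=(X_\psi-i\psi)\nabla f$. We call $\psi$ \emph{$K$-admissible} if
$|\psi(n)|\lesssim(n/K)^{1/2}$ for $n\le K$. Finally, write $V=\partial F$, which
is real, and $\tilde V=\bar\partial F$.

\begin{lemma}\label{sizes}
Let $G$ be a distributional derivative of order $j\ge0$ of $V$ or $\tilde V$. Let
$K'\le K$, and let $\psi,\psi'$ be $K$-admissible. Up to a factor $O(K^\delta)$,
and uniformly in $r$ and $s$, the following bounds hold in every $L^p(\mu)$,
$p<\infty$:
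$$
\begin{array}{ll}
\Gamma_{K,s}G(\xi): & \kappa_K^{-j},\\[2pt]
X_\psi\Gamma_{K',s}G(\xi): & \kappa_K\kappa_{K'}^{-j-1},\\[2pt]
\Delta_KV(\xi),\ \Delta_K\tilde V(\xi): & \min(1,Kr)^{1/2},\\[2pt]
(1-\Gamma_{K,s})F(\xi),\ X_\psi\Gamma_{K,s}F(\xi),\
X_\psi X_{\psi'}\Gamma_{K,s}F(\xi):\quad & \kappa_K .
\end{array}
$$
Moreover, $\Delta_KV(\xi)$, $\Delta_K\tilde V(\xi)$, $\Delta_KF(\xi)$,
$X_\psi\Delta_KF(\xi)$ and their differentials in $u$ are
$O(K^C(1+|u|)^C\sqrt r)$ pointwise.
\end{lemma}

\begin{proof}
By \eqref{var}, $\Gamma_{K,s}G(\xi)$ is the convolution of $G$ with a Gaussian of
variance $\asymp\kappa_K^2$, evaluated at
$\sum_{n\le K/2}\xi_n+s\sum_{K/2<n\le K}\xi_n$. Since $V$ and $\tilde V$ have
polynomial growth, each derivative can be put on the Gaussian, at the cost of
$\kappa_K^{-1}$. The operator $X_\psi$ produces one derivative and a Gaussian
factor of variance at most
$$
\sum_{n\le K}\psi(n)^2\,\E_\mu|\xi_n|^2\lesssim\kappa_K^2\log(2K).
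$$
The bounds on the differences follow from the mean value theorem and \eqref{var},
because $\sum_{K/2<n\le K}\xi_n$ has variance $O(Kp_K^2)$. The pointwise bounds
follow in the same way from $\sum_{n\le K}|\xi_n|\lesssim K^{3/2}p_K|u|$.
\end{proof}

The flow $\Phi^N$ is smooth and conserves $|u|$. By Liouville's theorem it
preserves $d\rho_N=Z_N^{-1}e^{-U_N}d\mu$, and $\rho_N\lesssim\mu$ by Jensen's
inequality. Until Section \ref{sec:thm2}, $u(t)$ denotes the solution of
\eqref{trunc} with law $\rho_N$, and all indices and frequencies are at most $N$.

All moments of $E_N\NN_n$ are bounded, so those of $\dot u_n(t)$ are $O(n)$. Let
$f$ be a function of $\Pi_Ku$ whose moments are $O(Y)$, and whose differential
has moments $O(K^CY)$. By stationarity and the Gagliardo--Nirenberg inequality in
$t$, the supremum of $|f(u(t))|$ over a unit interval has moments $O(K^\delta Y)$.
We use this without further mention. Summing over $K$ the resulting bounds for
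$\Delta_K\NN_n$, we get
\begin{equation}\label{Nbound}
\Big\|\sup_{|t-t_0|\le1}|E_N\NN_n(u(t))|\Big\|_{L^p}\lesssim1 .
\end{equation}

\subsection{The linearized equation}

In this subsection $\NN$ and $U$ stand for $\Pi_NE_N\NN$ and $U_N$. The linearized
equation is
\begin{equation}\label{lin}
i\dot w=z^2w+D\NN(u)[w].
\end{equation}
The operator $D\NN$ has a large part which does not oscillate in time: a
variation of the actions $|u_n|^2$ changes the speeds of rotation of the modes. To
isolate this part, put
$$
\psi_r(n)=\varphi_n(r)^2,\qquad
\gamma(r)=\E_\mu\,\partial\bar\partial V(\xi),\qquad
d\nu=\gamma(r)r^{-a_0-1}dr,
$$
$$
Rw=\int2\Re\langle\psi_ru,w\rangle\,\psi_ru\,d\nu(r),\qquad
B(\psi)=(X_\psi-i\psi)\NN=\nabla X_\psi U .
$$
By homogeneity, $\gamma$ is a positive multiple of $(\E_\mu|\xi|^2)^{\alpha/2-1}$.
Hence $\gamma\asymp(1-r)^{\alpha/2-1}$. For every $K$,
\begin{equation}\label{adm}
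\psi_r=\beta_K(r)\cdot(\text{a $K$-admissible sequence}),\qquad
\int\beta_K^2\,d\nu\lesssim K^a,
\end{equation}
where $\beta_K=\min((Kr)^{1/2},(Kr)^2)$.

Let $\mathcal L\subset L^2(\nu)$ be the real span of the functions
$r\mapsto\psi_r(n)$, $n\le N$. For
$W=(v,q,m)\in\HH=\C^N\times\mathcal L\times\mathcal L$ write
$$
\theta=\int q(r)\psi_r\,d\nu(r),\qquad \pi W=v+i\theta u .
$$
Consider the linear system
\begin{equation}\label{ext}
\begin{aligned}
i\dot v&=(z^2+D\NN-R)v+B(\theta),\\
\dot q&=-m,\\
\dot m(r)&=2\Re\langle B(\psi_r),v\rangle+X_\theta X_{\psi_r}U .
\end{aligned}
\end{equation}

\begin{lemma}\label{lift}
{\rm(a)} Let $w$ solve \eqref{lin}. Put $m(r)=2\Re\langle\psi_ru,w\rangle$, let
$q$ be any primitive of $-m$ in $\mathcal L$, and put $v=w-i\theta u$. Then $W$
solves \eqref{ext}. We call $W$ a lift of $w$.

{\rm(b)} The system \eqref{ext} preserves the form
$$
\omega(W,W')=2\Re\langle iv,v'\rangle+\int(mq'-m'q)\,d\nu .
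$$

{\rm(c)} If $W$ is the lift of $w$ with $q(t)=0$, and $W'$ is any solution of
\eqref{ext}, then $\omega(W,W')=2\Re\langle iw(t),\pi W'(t)\rangle$.
\end{lemma}

\begin{proof}
We have $Rv=Rw=-\dot\theta u$, which gives the first equation of \eqref{ext}. The
third is the linearization of $\frac d{dt}\langle\psi_ru,u\rangle=X_{\psi_r}U$.
For (b), the operator $z^2+D\NN-R$ is symmetric for $\Re\langle\cdot,\cdot\rangle$.
So the first term of $\omega$ has derivative
$2\Re\langle B(\theta),v'\rangle-2\Re\langle B(\theta'),v\rangle$. The second has
the opposite derivative, since $X_\theta X_{\theta'}=X_{\theta'}X_\theta$. Part
(c) is the value of $\omega$ at time $t$.
\end{proof}

The mean potential is large as well, and we include its diagonal in the free
flow. Let
$$
\mathsf D_{lk}=\int_0^1r^{-a_0}\,\E_\mu V(\xi)\,\varphi_l\varphi_k\,dr,\qquad
\lambda_n=\frac{\pi^2}{16}(4n+d-3)^2+\one_{n\ge n_0}\mathsf D_{nn}.
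$$
By \eqref{bessel},
\begin{equation}\label{shift}
|\mathsf D_{lk}|\lesssim\min(k,l)^{1/4},\qquad
|\mathsf D_{ll}-\mathsf D_{kk}|\lesssim|l-k|^{1/4}.
\end{equation}
For a large fixed $n_0$ we thus have $\lambda_n\asymp n^2$ and
$\lambda_{n+1}-\lambda_n\asymp n$. The operator $\E_\mu R$ is diagonal, with
entries $O(n^{a-2})$. Therefore $z^2+\E_\mu(D\NN-R)-\lambda$ is the sum of a
bounded operator and the off-diagonal part of $\mathsf D$.

We now pass to the unknown $e^{i\lambda t}v$, and split the remaining coefficients
of \eqref{ext} into sums over $K$. The linear and antilinear parts of
$\Delta_K(D\NN-R)$ become the matrices
\begin{align*}
(\mathsf A_K^-)_{lk}&=e^{i(\lambda_l-\lambda_k)t}\int_0^1r^{-a_0}
\varphi_l\varphi_k\,\Delta_K\big(V(\xi)-\gamma\xi_l\bar\xi_k\big)dr,\\
(\mathsf A_K^+)_{lk}&=e^{i(\lambda_l+\lambda_k)t}\int_0^1r^{-a_0}
\varphi_l\varphi_k\,\Delta_K\big(\tilde V(\xi)-\gamma\xi_l\xi_k\big)dr .
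\end{align*}
Next, $B(\psi)=\sum_KB_K(\psi)$, where
$$
B_K(\psi)=(X_\psi-i\psi\Pi_K)\Delta_K\NN-i\psi P_KE_{K/2}\NN .
$$
We put
$$
\mathsf B_K=\big(e^{i\lambda t}B_K(\psi_r)\big)_r\in L^2(\nu;\C^N),\qquad
\mathsf S_K=\big(X_{\psi_r}X_{\psi_{r'}}\Delta_KU\big)_{r,r'}\in L^2(\nu\otimes\nu).
$$
These four objects depend only on $t$ and $\Pi_Ku(t)$.

\subsection{The key estimate and the stability lemma}

Let $T_K$ be the largest number $2^{-j}$ which is at most $K^{-1/4}$. Given $M$
and an interval $I$ of length $T_M$, write $K_*=\max(K,M)$. For an object $f$ of
frequency $K$ set
$$
[f]^2=\int_{|\tau|\le K_*^{C_1}}\langle\tau\rangle^{-2b}
\Big\|\int_Ie^{i\tau t}f(t)\,dt\Big\|^2d\tau .
$$
Matrices carry the operator norm, and $[\mathsf A_K]=[\mathsf A_K^-]+[\mathsf A_K^+]$.
The constant $C_1=C_1(d,\alpha,a)$ is fixed in Lemma \ref{stability}.

\begin{proposition}\label{key}
There is $M_0$ such that, for $M_0\le M\le N$ and $|I|=T_M$,
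\begin{equation}\label{HM}
\rho_N\big([\mathsf A_M]+[\mathsf B_M]+[\mathsf S_M]\ge|I|M^{-\varepsilon}\big)
\le M^{-Q}.
\end{equation}
\end{proposition}

Bounds of this kind control the linearized flow. Give $\HH$ the norm
$$
\|W\|^2=|v|^2+M^{a-1}\|q\|_{L^2(\nu)}^2+M^{1-a}\|m\|_{L^2(\nu)}^2 .
$$
Its inner product is $\omega(W,\Omega W')$, for an operator $\Omega$ of norm at most
$1$. Define
\begin{gather*}
\Xi_K=K_*^\varepsilon\big([\mathsf A_K]+M^{\frac{1-a}2}[\mathsf B_K]
+M^{1-a}[\mathsf S_K]\big),\\
\Xi=\max\big(|u|/M,\ \max_K\Xi_K\big),\qquad \chi_I=\min\big(1,(2-\Xi)_+\big).
\end{gather*}

\begin{lemma}\label{stability}
Let $M$ be large and $\Xi\le2$. For every solution of \eqref{ext} and every
$t_0\in I$,
\begin{equation}\label{stab}
\|(e^{i\lambda t}v,q,m)\|_{H^b(I;\HH)}\lesssim\|W(t_0)\|.
\end{equation}
The function $\chi_I$ of $u(t_0)$ is Lipschitz. Almost everywhere, its derivative
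along a solution $w$ of \eqref{lin} is $O(\Lambda_I\|W(t_0)\|)$, where $W$ is any
lift of $w$ and
$$
\Lambda_I=\one_{|u|\ge M}+\sum_KK_*^C\one_{\Xi_K\ge1}.
$$
\end{lemma}

\begin{proof}
Let $y=(e^{i\lambda t}v,q,m)$. We have
$\|y\|_{H^b(I)}\lesssim\|y(t_0)\|+\|\one_I\dot y\|_{H^{b-1}}$. It suffices to show
that the last term is $o(\|y\|_{H^b(I)})$ as $M\to\infty$.

The equation $\dot q=-m$ contributes the factor $M^{a-1}|I|^{1-\delta}=o(1)$. The
mean part contributes $|I|^{3/5-b}$, by Lemma \ref{kato}(b) and the standard
inequality $\|\one_Ig\|_{H^{b-1}}\lesssim|I|^{3/5-b}\|g\|_{H^{-2/5}}$.

Let $f$ be the part of frequency $K$ of the coefficients. We estimate
$\int_I\langle fy,y'\rangle dt$ for $y'\in H^{1-b}$. Suppose first that the time
frequencies of $y$ and $y'$ are at most $K_*^{C_1}/2$. By Fourier inversion and
the Cauchy--Schwarz inequality, the integral is
$$
\lesssim K_*^{-\varepsilon}\,\Xi_K\|y\|_{H^b}\|y'\|_{H^b}
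\lesssim K_*^{-\varepsilon+2C_1\delta}\|y\|_{H^b}\|y'\|_{H^{1-b}} .
$$
On the other hand, $|u|\le2M$. Hence $\Delta_KR$, $\mathsf B_K$ and $\mathsf S_K$
are $O(K_*^C)$, and the potentials $r^{-a_0}\Delta_KV$, $r^{-a_0}\Delta_K\tilde V$
are $O(K_*^Cr^{-3/4})$ by Lemma \ref{sizes}. By Lemma \ref{kato}(a), the integral
is always $O(K_*^C\|y\|_{H^{2/5}}\|y'\|_{H^{2/5}})$. If $C_1$ is large, the high
time frequencies of $y$ or $y'$ therefore contribute at most the factor
$K_*^{-1}$. The sum over $K$ of all these factors is $o(1)$. This proves
\eqref{stab}.

By \eqref{stab} and \eqref{adm}, $\sup_I|\Pi_Kw|\lesssim K_*^C\|W(t_0)\|$. The
pointwise bounds of Lemma \ref{sizes} then show that the derivative of $\Xi_K$ is
$O(K_*^C\|W(t_0)\|)$. The derivative of $|u|$ is at most $|v|$. A term in the
maximum defining $\Xi$ affects $\chi_I$ only where it is at least $1$.
\end{proof}

We prove Proposition \ref{key} by downward induction. \emph{From now until the
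end of Section \ref{sec:key}, we fix $M$ and $I$, and assume \eqref{HM} at all
frequencies $K$ with $M^{1+\varepsilon}<K\le N$.} For $M=N$ this assumption is
empty.

Call an event \emph{negligible} if its probability is
$O(M^{C-(1+\varepsilon)Q})$. For a random variable $X$ and a number $Y>0$, write
$X\prec Y$ if $|X|\lesssim M^{C\delta}Y$ outside a negligible event and all
moments $\|X\|_{L^p}$ are $O(M^CY)$. This holds in particular if all moments are
$O(M^{C\delta}Y)$.

If $X\prec Y$, the integral of $|X|^2$ over any negligible event is
$O(M^{C-(1+\varepsilon)Q}Y^2)$. To see this, split according to whether
$|X|\le M^{C+1}Y$. By Fubini's theorem and Markov's inequality, bounds $\prec$
which are uniform in a parameter can therefore be integrated in that parameter,
in $L^1$ or in $L^2$.

\subsection{Estimates based on size}

Put $\ell(r)=|I|+r^{1/2}|I|^{1/4}$. Since $a>6/5$,
\begin{equation}\label{eta}
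\int_0^1r^{-a}\min(1,Kr)^{1/2}\ell(r)\,dr\lesssim\eta_K:=|I|K_*^{a-1}.
\end{equation}
For a function $f$ with values in $\C^N$ write
$$
\|f\|_{\tau_0}=\|\one_Ie^{i(\tau_0+\lambda)t}f(u(t))\|_{H^{-b}} .
$$
Fix $c_0>0$ such that $\lambda_l\ge4c_0K^2$ whenever $l>K/2$.

\begin{lemma}\label{trivial}
Let $K\le M^{1+\varepsilon}$ and $|\tau_0|\le c_0K^2$.
\begin{itemize}
\item[(a)] The function $f=P_KE_{K/2}\NN$ satisfies
$\|f\|_{\tau_0}\lesssim\|X_{z^2/K^2}f\|_{\tau_0}+e$, where
$e\prec|I|^{1/2}K^{a-2}$.
\item[(b)] Let $f$ be obtained from $\Gamma_{K,s}\Delta_K\NN$ or from
$P_KE_{K/2}\NN$ by applying at most two operators $X_\psi$, with $\psi$
$K$-admissible. Then $\|f\|_{\tau_0}\prec K^{-1/2}\eta_K$.
\item[(c)] $\|e^{i\lambda t}P_Ku\|_{H^b(I)}\prec K^{-1/2}$.
\item[(d)] $\Xi_K\prec M^{-\varepsilon}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Use Bessel's inequality on $r>1/K$ and the boundedness of the $\varphi_l$ on
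$r<1/K$. This shows that
\begin{equation}\label{block}
h(r)\prec1\quad\Longrightarrow\quad
\Big|P_K\Big(\int_0^1r^{\frac12-a_0}h\varphi_l\,dr\Big)_l\Big|\prec K^{a-1}.
\end{equation}
So $\sup_I|f|\prec K^{a-1}$, which proves the claim if $K^2|I|\le1$.

Suppose that $K^2|I|>1$. By Plancherel's theorem, the time frequencies
$|\tau|>c_0K^2$ contribute $\prec K^{-1}|I|^{1/2}K^{a-1}$. For the other $\tau$ we
have $\tau+\tau_0+\lambda_l\gtrsim K^2$, and we integrate by parts, using
$$
\frac d{dt}f(u(t))=-X_{z^2}f+Df[-iE_N\NN].
$$
The boundary terms are $\prec K^{a-3}\le|I|^{1/2}K^{a-2}$. By \eqref{var} and
\eqref{Nbound}, $K^{-2}Df[-iE_N\NN]$ is an integral as in \eqref{block}, with
$\sup_I|h|\prec p_K$. By Lemma \ref{sieve}(a) and \eqref{ints}, it contributes
$\prec|I|^{1/2}K^{a-2}$.

(b) Unless $f=P_KE_{K/2}\NN$, Lemma \ref{sizes} shows that $f$ is, up to a
projection, of the form $(\int r^{1/2-a_0}h\varphi_l\,dr)_l$ with
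$\|h\|_{L^2(I)}\prec|I|^{1/2}\kappa_K$. Lemma \ref{sieve}(a) and \eqref{eta} give
$$
\|f\|_{\tau_0}\prec\int_0^1r^{\frac12-a}\kappa_K\,\ell\,dr\lesssim K^{-1/2}\eta_K .
$$
The remaining case follows from (a).

(c) The bound just proved also applies to $(E_N-E_{K/2})\NN$. Hence it holds for
$P_KE_N\NN$. It holds for $(z^2-\lambda)P_Ku$ as well, because
$|z_n^2-\lambda_n|\lesssim n^{a-1}$. Interpolation with $L^2$ replaces $H^{-b}$ by
$H^{b-1}$, at the cost of $M^{C\delta}$. Since $\eta_K\le1$, (c) follows from the
equation.

(d) The potentials in $\mathsf A_K^\pm$ contribute $\prec\eta_K$ to
$[\mathsf A_K]$, by Lemmas \ref{sizes} and \ref{sieve}(a). So does $\Delta_KR$,
since
$$
\|\Delta_KR\|\lesssim K^{a-2}+\int|\psi_rP_Ku|\,|\psi_r\Pi_Ku|\,d\nu\prec K^{a-1}.
$$
Here we used $|\psi_rP_Ku|\prec K^{-1/2}\min(1,Kr)^2$ and
$|\psi_r\Pi_Ku|\prec\sqrt r$. By (b) and \eqref{adm},
$[\mathsf B_K]\prec K^{(a-1)/2}\eta_K$. Finally,
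\begin{equation}\label{grad}
\nabla\Delta_KU=\Pi_K\Delta_K\NN+P_KE_{K/2}\NN
\end{equation}
and
$$
X_\psi X_{\psi'}\Delta_KU
=2\Re\big\langle(X_{\psi'}-i\psi')\nabla\Delta_KU,\ i\psi\Pi_Ku\big\rangle .
$$
Multiplication maps $H^{-b}\times H^b$ to $H^{-b}$. So (b), (c) and \eqref{adm}
give $[\mathsf S_K]\prec K^{a-1}\eta_K$. Altogether,
$$
\Xi_K\prec K_*^\varepsilon(K_*/M)^{2(a-1)}M^{-4\varepsilon}\le M^{-\varepsilon}.
\qedhere
$$
\end{proof}

For $K>M^{1+\varepsilon}$, divide $I$ into intervals of length $T_K$. The induction
hypothesis gives $\rho_N(\Xi_K\ge1)\lesssim K^{1-Q}$. Together with Lemma
\ref{trivial}(d), this yields
\begin{equation}\label{cutoff}
\rho_N(\chi_I<1)+\E\Lambda_I^4\lesssim M^{C-(1+\varepsilon)Q}.
\end{equation}
Fix $t_0\in I$. Let $\OO:\HH\to H^b(I;\C^M)$ send $W(t_0)$ to
$e^{i\lambda t}\Pi_M\pi W(t)$, where $W$ solves \eqref{ext}. We have
$|\theta(n)|\lesssim n^{a/2}\|q\|_{L^2(\nu)}$, and $H^b(I)$ is an algebra. So
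\eqref{stab} and Lemma \ref{trivial}(c) give
\begin{equation}\label{O}
\one_{\chi_I>0}\,\|\OO\|^2\lesssim
1+M^{1-a}\sum_{K\le M}K^a\|e^{i\lambda t}P_Ku\|_{H^b(I)}^2\prec1 .
\end{equation}

\subsection{Integration by parts along the nonlinear flow}

Let $T$ be a real-linear map from a real Hilbert space, with orthonormal basis
$(\epsilon_j)$, to a space of complex matrices. Put
$$
\sigma(T)^2=\Big\|\sum_j(T\epsilon_j)(T\epsilon_j)^*\Big\|
+\Big\|\sum_j(T\epsilon_j)^*(T\epsilon_j)\Big\| .
$$
This is a norm, it does not depend on the basis, and
$\sigma(T\circ O)\le\sigma(T)\|O\|$. For scalars and column vectors it is
equivalent to the Hilbert--Schmidt norm. For matrices of size at most $M^C$ and
independent real standard Gaussians $g_j$, the noncommutative Khinchin inequality
\cite[Theorem 4.1.1]{Tr} gives
\begin{equation}\label{NCK}
\E\Big\|\sum g_jT\epsilon_j\Big\|^2\lesssim\log M\cdot\sigma(T)^2 .
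\end{equation}

Let $K\le M$. Let $\Psi(t,u)$ take its values in $\C$, in $\C^N$, or in the
matrices of size at most $M^C$, with $E_K\Psi$ smooth in $u$. Define
$$
T_sy=\int_I(\Gamma_{K,s}DE_K\Psi)(t,u(t))\big[e^{-i\lambda t}y(t)\big]\,dt,
\qquad y\in H^b(I;\C^K),
$$
and put $y^*(t)=e^{i\lambda t}z^{-2}P_KE_N\NN(u(t))$.

\begin{lemma}\label{decoupling}
Suppose that all moments of $DE_K\Psi$ are $O(M^CY)$, uniformly in $t$, and that
$$
K^{-1}\sigma(T_s)+\|T_sy^*\|\prec Y
$$
uniformly in $s$. Then, uniformly in $s$,
$$
Z:=\int_I(\Gamma_{K,s}-\Gamma_{K,0})\Psi(t,u(t))\,dt\prec Y .
$$
\end{lemma}

\begin{proof}
Let $f=(\Gamma_{K,s}-\Gamma_{K,0})\Psi$, so that $E_{K/2}f=0$. Let $\mathsf e$ run
over the coordinate vectors in the range of $P_K$ and their multiples by $i$. Let
$z_{\mathsf e}$ be the corresponding $z_n$. The Gaussian covariance identity,
applied in these coordinates, gives for every compactly supported Lipschitz
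function $H$
\begin{equation}\label{ibp}
\int fH\,d\rho_N=\sum_{\mathsf e}\frac1{2z_{\mathsf e}^2}\int
\tilde f[\mathsf e]\,\big(DH[\mathsf e]-H\,DU_N[\mathsf e]\big)\,d\rho_N,
\end{equation}
where $\tilde f=\int_0^s\Gamma_{K,s'}DE_K\Psi\,ds'$.

Let $\mathsf n$ be the Euclidean norm in the scalar and vector cases, and a
Schatten norm of even order $\asymp\log M$ in the matrix case. It is equivalent to
the operator norm. By H\"older's inequality, $|D^2\mathsf n|\lesssim\log M/\mathsf n$.
Put $Y_1=M^{C'\delta}Y$, where $C'$ exceeds the exponents $C$ in the hypothesis and
in \eqref{O} by a sufficient margin. For a large $p$ let
$$
g(x)=\min\Big(1,\frac{x}{M^\delta Y_1}\Big)^p,\qquad
\mathsf h=g(\mathsf n)\,D\mathsf n .
$$
Then $|\mathsf h|\le g(\mathsf n)$ and
$|D\mathsf h|\lesssim\log M\cdot g(\mathsf n)/\mathsf n$. Writing
$\mathsf n=\mathsf n(Z)$, we have
$$
\E\big[\chi_I\,\mathsf n\,g(\mathsf n)\big]
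=\int_I\E\big[\chi_I\,\mathsf h(Z)[f(t,u(t))]\big]\,dt .
$$
For each $t$, regard $H=\chi_I\mathsf h(Z)$ as a function of $u(t)$. The law of
$u(t)$ is $\rho_N$, so \eqref{ibp} applies. It produces three terms.

The term containing $DU_N$ is at most
$\E[\chi_Ig(\mathsf n)\int_0^s\mathsf n(T_{s'}y^*)ds']$.

The term containing $D\chi_I$ is $O(M^{C-(1+\varepsilon)Q}Y)$. This follows from
Lemma \ref{stability} and \eqref{cutoff}, since the lift of $\mathsf e$ with $q=0$
has norm $O(M^C)$ when $|u|\le2M$.

In the last term the derivative falls on $Z$. Let $W^{\mathsf e,t}$ be the value at
$t_0$ of the lift, with $q(t)=0$, of the solution of \eqref{lin} such that
$w(t)=\mathsf e$. The derivative of $Z$ in this direction is $T'W^{\mathsf e,t}$,
where
$$
T'=\big(T_s(\Pi_{K/2}+sP_K)-T_0\Pi_{K/2}\big)\OO .
$$
Expand $W^{\mathsf e,t}$ in an orthonormal basis $(\epsilon_j)$ of $\HH$. By Lemma
\ref{lift}(c), its coordinates are
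$$
\omega(W^{\mathsf e,t},\Omega\epsilon_j)
=2\Re\big\langle i\mathsf e,\ e^{-i\lambda t}(\OO\Omega\epsilon_j)(t)\big\rangle .
$$
After summation in $\mathsf e$ and integration in $t$, the last term thus equals
$$
\E\Big[\chi_I\sum_jD\mathsf h(Z)[T'\epsilon_j,T''\epsilon_j]\Big],\qquad
T''=\int_0^sT_{s'}\,ds'\circ(-iz^{-2}P_K)\,\OO\,\Omega .
$$
The sum over $j$ is the expectation in $(g_j)$ of
$D\mathsf h(Z)[\sum g_jT'\epsilon_j,\sum g_jT''\epsilon_j]$. By \eqref{NCK} it is
$$
\lesssim\log^2M\cdot\sigma(T')\sigma(T'')\,g(\mathsf n)/\mathsf n .
$$
By \eqref{O} and the hypothesis, $\one_{\chi_I>0}\,\sigma(T')\sigma(T'')\prec Y^2$.

Collecting the three terms, we obtain
$$
\E\big[\chi_I\,\mathsf n\,g(\mathsf n)\big]\lesssim
\E\big[\chi_I\,g(\mathsf n)(Y_1+Y_1^2/\mathsf n)\big]+M^{C-(1+\varepsilon)Q}Y_1 .
$$
Where $\mathsf n$ exceeds a large multiple of $Y_1$, the first term on the right is
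absorbed by the left side. Elsewhere it is $O(M^{-\delta p}Y_1)$. Taking $p$ large,
we see that $\{\chi_I=1,\ \mathsf n\ge M^\delta Y_1\}$ is negligible. So is
$\{\chi_I<1\}$, by \eqref{cutoff}. Finally, the moments of $Z$ are $O(M^CY)$ by the
Gaussian Poincar\'e inequality.
\end{proof}

\subsection{Proof of Proposition \ref{key}}\label{sec:key}

Write $\av f=\|\int_Ie^{i\tau t}f(t,u(t))\,dt\|$. In the next lemma, the functions
$F$, $V$, $\tilde V$ and their derivatives are evaluated at $\xi(r)$.

\begin{lemma}\label{cancel}
Let $K\le M$, and let $\psi$ be $K$-admissible and vanish for $n>K$. Uniformly in
$\tau,r,s$,
\begin{align}
\av{\Delta_KV}+\av{X_\psi\Gamma_{K,s}V}&\prec|I|^{1/2}\sqrt r\,\kappa_K,\label{c1}\\
\av{\Gamma_{K,s}\partial\bar\partial V-\gamma}&\prec|I|^{1/2}\sqrt r\,\kappa_K^{-1},
\label{c2}\\
\av{(e^{i\lambda_lt}\varphi_l\,\Gamma_{K,s}(\bar\partial V-\gamma\xi_l))_l}
&\prec|I|^{1/2}\sqrt r,\label{c3}\\
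\av{(e^{i\lambda_lt}\varphi_l\,(X_\psi-i\psi(l))\Delta_KF)_l}&\prec|I|^{1/2}p_K .
\label{c4}
\end{align}
Moreover, let $f$ be one of the two matrices
$$
e^{i(\lambda_l-\lambda_k)t}\varphi_l\varphi_k\Delta_K(V-\gamma\xi_l\bar\xi_k),
\qquad
e^{i(\lambda_l+\lambda_k)t}\varphi_l\varphi_k\Delta_K(\tilde V-\gamma\xi_l\xi_k),
$$
restricted to $k,l\le M^C$. Then
\begin{equation}\label{c5}
\av f\prec\ell^{1/2}\sqrt r\,\kappa_K .
\end{equation}
\end{lemma}

\begin{proof}
We apply Lemma \ref{decoupling} repeatedly, and first describe the part of the
argument which is common to all cases. Let $T_s^{\tau'}$ be the restriction of
$T_s$ to the functions $e^{i\tau't}y$, $y\in\C^K$. By the Fourier transform,
$$
\sigma(T_s)^2\lesssim\int\langle\tau'\rangle^{-2b}\sigma(T_s^{\tau'})^2d\tau' .
$$
So it suffices to bound $\sigma(T_s^{\tau'})$ uniformly in $\tau'$.

Apart from the terms containing $\gamma$, the differential in the direction $w$ is
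a sum of $O(1)$ terms of the form
$$
h(t)\sum_{j\le K}c_jw_j\quad\text{or}\quad h(t)\sum_{j\le K}c_j\bar w_j,\qquad
|c_j|\lesssim Kp_K .
$$
These are multiplied by the factors in $l,k$ displayed in the statement. Call an
entry \emph{paired} if $j=l$ or $j=k$ and the two corresponding exponentials
cancel. Suppose that $\sup_I|h|\prec H$. By Lemma \ref{sieve}, the unpaired entries
contribute to $K^{-1}\sigma(T_s^{\tau'})$ at most
\begin{equation}\label{unpaired}
|I|^{1/2}p_KH\quad\text{for scalars and vectors},\qquad
\ell^{1/2}p_KH\quad\text{for matrices}.
\end{equation}
We have $K^{-1}(\sum|c_j|^2)^{1/2}\lesssim\kappa_K$. So the paired entries
contribute at most $\kappa_K$ times the norm of the time integral of their
coefficient. This coefficient is a scalar in the vector case, and a vector in the
matrix case. The terms containing $\gamma$ have only paired entries.

The quantity $\|T_sy^*\|$ also obeys \eqref{unpaired}. Indeed,
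$\sup_I\sum|c_jy_j^*|\prec p_K$ by \eqref{Nbound}, and Lemma \ref{sieve}(a)
applies. For the terms containing $\gamma$ we use $\gamma\lesssim\kappa_K^{-2}$ and
$\gamma(\sum_{k\le K}|\xi_k|^2)^{1/2}\prec\kappa_K^{-1}$. These agree with the
values of $H$ below.

Finally, a function $\Gamma_{K,s}\Psi$ with $\E_\mu\Psi=0$ is written as
$$
(\Gamma_{K,s}-\Gamma_{K,0})\Psi+\sum_{K'<K}\Delta_{K'}\Psi ,
$$
and Lemma \ref{decoupling} is applied at each of the $O(\log M)$ frequencies
$K'\le K$. All the values of $H$ come from Lemma \ref{sizes}.

\emph{Scalars.} There are no paired entries. For $\Delta_KV$ we have
$H=\kappa_K^{-1}$. For $X_\psi V$ at frequency $K'$ we have
$H=\kappa_K\kappa_{K'}^{-2}$. Here we used that, for $j\le K'$,
$$
|\psi(j)|\lesssim(K'/K)^{1/2}\le\kappa_K/\kappa_{K'} .
$$
For $\partial\bar\partial V-\gamma$ we have $H=\kappa_{K'}^{-3}$. Since
$p_{K'}=\sqrt r\,\kappa_{K'}^2$, this proves \eqref{c1} and \eqref{c2}.

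\emph{Vectors.} In \eqref{c3} the mean vanishes, because $\bar\partial V$ is odd. At
frequency $K'$ we have $H=\kappa_{K'}^{-2}$, and the coefficient of the paired
entries is $\Gamma_{K',s'}\partial\bar\partial V-\gamma$. By \eqref{c2}, both
contributions are $\prec|I|^{1/2}\sqrt r$.

In \eqref{c4} we have $H=1$. The coefficient of $r^{-1/2}\varphi_jw_j$ is
$$
\big(X_\psi+i\psi(j)-i\psi(l)\big)\Gamma_{K,s'}V,
$$
which equals $X_\psi\Gamma_{K,s'}V$ when $j=l$. By \eqref{c1}, the paired entries
contribute $\prec|I|^{1/2}\sqrt r\,\kappa_K^2=|I|^{1/2}p_K$.

\emph{Matrices.} Here $H=\kappa_K^{-1}$. We have $\partial\tilde V=\bar\partial V$
and $\partial V=\overline{\bar\partial V}$. Hence the coefficient of the paired
entries is the vector in \eqref{c3}, or its conjugate. These entries therefore
contribute $\prec\kappa_K|I|^{1/2}\sqrt r$. In the second matrix, the entries of
$\partial\tilde V$ with $j=k=l$ have been counted twice. They form a diagonal
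tensor, which contributes $\prec|I|p_KH$. This proves \eqref{c5}.
\end{proof}

We now estimate the three quantities in \eqref{HM}.

\emph{The matrices.} Take $K=M$ and $|\tau|\le M^{C_1}$. We claim that \eqref{c5}
holds without the restriction on $k,l$. Let $C_2$ be large compared with $C_1$, and
consider the entries with $\max(k,l)>M^{C_2}$. They contain no term with $\gamma$.
The diagonal entries of the first matrix are bounded by \eqref{c1}. In all other
entries we integrate by parts in $t$. By Lemma \ref{sizes} and \eqref{Nbound}, they
are bounded by $X/|\lambda_l\mp\lambda_k|$, for a single variable
$X\prec M^C\sqrt r\,\kappa_M$. Schur's test proves the claim if $C_2$ is large.
Integrating in $r$ and using \eqref{eta}, we get
$$
[\mathsf A_M]\prec\int_0^1r^{\frac12-a}\kappa_M\,\ell^{1/2}dr
\lesssim M^{-\frac12}|I|^{-\frac12}\eta_M\lesssim|I|M^{a-\frac{11}8}.
$$

\emph{The vectors.} Let $\psi$ be $M$-admissible. By \eqref{c4} and \eqref{ints},
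the first term of $B_M(\psi)$ has norm $\|\cdot\|_0\prec|I|^{1/2}M^{a-2}$. For the
second term we use Lemma \ref{trivial}(a) and the identity
$$
X_{z^2/M^2}P_ME_{M/2}\NN=\sum_{K<M}\frac{K^2}{M^2}\,
P_M\Big(X_{z^2/K^2}-i\frac{z^2}{K^2}\Pi_K\Big)\Delta_K\NN .
$$
Applying \eqref{c4} to each summand gives the same bound. By \eqref{adm},
$$
[\mathsf B_M]\prec M^{a/2}|I|^{1/2}M^{a-2}\lesssim|I|M^{-6\varepsilon}.
$$

\emph{The scalars.} Let $f=X_\psi X_{\psi'}\Delta_MU$, with $\psi,\psi'$
$M$-admissible. For $|\tau|\le c_0M^2$, apply Lemma \ref{decoupling} to
$\Psi=e^{i\tau t}f$, with $K=M$. By \eqref{grad} and Lemma \ref{trivial}(b),
$$
M^{-1}\sigma(T_s)\prec M^{-3/2}\eta_M=|I|M^{a-5/2}.
$$
We have $|y^*|\prec M^{-3/2}$, so \eqref{block} gives the same bound for $T_sy^*$.
Hence $\av f\prec|I|M^{a-5/2}$.

For the remaining $\tau$, note that $f\prec M^{-1/2}$ by Lemma \ref{sizes} and
\eqref{ints}. By Plancherel's theorem, these $\tau$ contribute to $[f]$ at most
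$|I|^{1/2}M^{-3/2}\lesssim|I|M^{a-5/2}$. By \eqref{adm},
$$
[\mathsf S_M]\prec|I|M^{2a-5/2}=|I|M^{-8\varepsilon}.
$$

If $\delta$ is small, the event in \eqref{HM} is thus negligible for large $M$. Its
probability is $O(M^{C-(1+\varepsilon)Q})$, with $C$ independent of $Q$. We choose
$Q$ with $\varepsilon Q>C+1$, and then $M_0$ large. This closes the induction and
proves Proposition \ref{key}. \qed

In particular, \eqref{cutoff} holds for all $M_0\le M\le N$.

\subsection{Proof of Theorem \ref{thm2}}\label{sec:thm2}

Fix $M\ge M_0$, and cover $[-T,T]$ by consecutive intervals $I$ of length $T_M$. For
$x\in\C^N$ put $u^N(t')=\Phi^N_{t'}x$ and
$$
\Xi'=\max_{K\le N}\frac{K^{1/4}}M\sup_{|t'|\le T}|\Delta_KU(u^N(t'))|,\qquad
\chi(x)=\min\big(1,(2-\Xi')_+\big)\prod_I\chi_I .
$$
The moments of $\Delta_KU$ are $O(K^{-1/2})$. So the term of index $K$ in $\Xi'$ is
at least $1$ with probability $O((MK^{1/8})^{-p})$, for every $p$. With
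\eqref{cutoff}, this gives $\rho_N(\chi<1)\to0$ as $M\to\infty$, uniformly in
$N\ge M$. For every set $\mathcal E$ and every $R'>0$,
$$
\mu(\mathcal E)\le e^{R'}\rho_N(\mathcal E)+\E_\mu U/R' .
$$
Hence $\{\chi<1\}$ and its image under $\Phi_t^N$ also have small $\mu$-measure.

Let $G(x)$ be $\chi(x)$ times the real or imaginary part of $(\Phi^N_tx)_n$. It now
suffices to prove, for fixed $M$, that
\begin{equation}\label{goal}
\E\big|G(\Phi^N_{-t}\Pi_Nu(t))-G(\Pi_Nu(0))\big|\lesssim N^{-1/8}.
\end{equation}
From here on, constants may depend on $M,T,n,C_0$.

Apply Lemma \ref{stability} on successive intervals. For almost every $x$ with
$\chi(x)>0$, every solution $w$ of \eqref{lin} and every lift $W$, we get
$$
|DG[w(0)]|\le\Lambda\,\|W(0)\|,\qquad \|\Lambda\|_{L^4(\rho_N)}\lesssim1 .
$$
The bound on $\Lambda$ comes from \eqref{cutoff} and the above estimate for $\Xi'$.
The initial values of lifts form a subspace of $\HH$. By the Riesz representation
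theorem, there is a solution $W^*=(v^*,q^*,m^*)$ of \eqref{ext} such that
$$
DG[w(0)]=\omega(W,W^*),\qquad\|W^*(0)\|\le\Lambda .
$$
We set $W^*=0$ where $\chi=0$. Let
$w^*(t',r)=\sum_k(\pi W^*(t'))_k\,\varphi_k(r)$. We claim that
\begin{equation}\label{wstar}
\sup_r\ \E_{\rho_N}\int_{-T}^T|w^*(t',r)|^2dt'\lesssim N^{a-1}.
\end{equation}
The part coming from $v^*$ is $O(1)$, by \eqref{stab} and Lemma \ref{kato}(a). The
other part of $w^*$ is at most
$$
\|q^*\|_{L^2(\nu)}
\Big(\int\Big|\sum_k\psi_{r'}(k)u_k^N\varphi_k(r)\Big|^2d\nu(r')\Big)^{1/2}.
$$
The square of the $L^4(\rho_N)$ norm of the second factor is
$\lesssim\sum_{k\le N}k^{a-2}$. This proves \eqref{wstar}.

The curve $\Pi_Nu$ solves \eqref{trunc} up to the error
$(\int_0^1\mathsf r\,\varphi_k\,dr)_k$, where
$$
\mathsf r=r^{\frac12-a_0}\big(F(\xi)-E_NF(\xi)\big).
$$
In the case of \eqref{Gal}, the first $\xi$ is replaced by $\sum_{k\le L}\xi_k$. In
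both cases $\|\mathsf r\|_{L^2(\mu)}\lesssim r^{1/2-a}\kappa_N$.

The law of $\Phi^N_{-t'}\Pi_Nu(t')$ is absolutely continuous. So the Lipschitz
function $G$ is differentiable at this point, almost surely for almost every $t'$.
By Lemma \ref{lift}(c),
$$
\Big|\frac d{dt'}G(\Phi^N_{-t'}\Pi_Nu(t'))\Big|
\le2\int_0^1|\mathsf r|\,|w^*(t',r)|\,dr .
$$
Here $w^*$ is computed along the trajectory of $\Phi^N$ which passes through
$\Pi_Nu(t')$ at time $t'$.

For fixed $t'$, the right side is a function of $u(t')$, whose law is at most
$C_0\mu$. This function vanishes unless $U_N\lesssim1$, because of the cutoff in
$\Xi'$. Up to a constant, we may therefore take its expectation under $\rho_N$, the
modes above $N$ being independent Gaussians. By the invariance of $\rho_N$, we may
then use one stationary trajectory for all $t'$. The Cauchy--Schwarz inequality,
\eqref{wstar} and \eqref{ints} now bound the left side of \eqref{goal} by a constant
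times
$$
N^{\frac{a-1}2}\int_0^1r^{\frac12-a}\kappa_N\,dr\lesssim N^{\frac{3a}2-2}
\le N^{-1/8}.
$$
This proves Theorem \ref{thm2}. \qed

\section{Application to the Gibbs measure: proof of Theorem \ref{thm1}}

Let $u^{(L)}$ solve \eqref{Gal} with initial value $u^0$. This flow is global, and it
preserves
$$
d\rho^{(L)}=Z_{(L)}^{-1}\,e^{-U(\Pi_Lu)}d\mu .
$$
Since $U(\Pi_Lu)\to U(u)$ in $L^1(\mu)$, we have $\rho^{(L)}\lesssim\mu$, and
$\rho^{(L)}\to\rho$ in total variation. By Theorem \ref{thm2}, for large $N$ all the
$u_n^{(L)}(t)$ with $L\ge N$ are close in $\rho$-measure to $(\Phi^N_t\Pi_Nu^0)_n$.
So $u_n^{(L)}(t)$ is a Cauchy sequence in $\rho$-measure, for each $n$ and $t$.

Let $s<s'<1/2$. By stationarity, the norm of $u^{(L)}$ in
$$
L^p([-T,T];H^{s'})\cap W^{1,p}([-T,T];H^{-2})
$$
is bounded in probability, for every $p<\infty$. For large $p$ this space embeds
compactly in $C([-T,T];H^s)$. Hence $u^{(L)}$ converges in measure in
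$C([-T,T];H^s)$. Call the limit $\Phi_tu^0$. Under $\rho$, its law at each time is
$\lim\rho^{(L)}=\rho$.

For $L\ge K$, both $\NN_n(\Pi_L\,\cdot)$ and $\NN_n$ lie within $O(K^{a-3/2})$ of
$E_K\NN_n$ in $L^1(\mu)$. The latter is a continuous function of finitely many
modes. We can therefore pass to the limit in the integrated form of \eqref{Gal},
letting first $L$ and then $K$ tend to infinity. Also $F(\Phi_tu^0)\in L^1_{loc}L^1$
almost surely, by Fubini's theorem. So $\Phi_tu^0$ solves \eqref{NLS}. This proves
(a) and the invariance of $\rho$.

Let $u$ be as in (c). The laws of $\Phi_tu(0)$ are not given to be bounded by a
multiple of $\mu$, so we argue through $\Phi^N$. Theorem \ref{thm2}, applied to the
stationary solution, shows that $(\Phi^N_t\Pi_N\,\cdot)_n\to(\Phi_t\,\cdot)_n$ in
$\mu$-measure. Applied to $u$, it shows that $(\Phi^N_t\Pi_Nu(0))_n\to u_n(t)$ in
probability. Thus $u(t)=\Phi_tu(0)$ almost surely for each $t$, and then for all $t$
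by continuity. This proves (c). Applying (c) to $t\mapsto\Phi_{t+t'}u^0$ gives the
group law in (b). \qed

\section{Appendix}

We collect here the linear estimates used above.

\begin{lemma}\label{kato}
Let $y\in H^b(\R;\ell^2)$ and $w(t,r)=\sum_k\varphi_k(r)e^{-i\lambda_kt}y_k(t)$.
\begin{itemize}
\item[(a)] $\sup_r\|w\|_{L^2_t}\lesssim\|y\|_{H^b}$ and
$\int_0^1r^{-3/4}\|w\|_{L^2_t}^2\,dr\lesssim\|y\|_{H^{2/5}}^2$.
\item[(b)] The off-diagonal part $\mathsf D'$ of $\mathsf D$ satisfies
$\|e^{i\lambda t}\mathsf D'e^{-i\lambda t}y\|_{H^{-2/5}}\lesssim\|y\|_{H^b}$.
\end{itemize}
\end{lemma}

\begin{proof}
Take the Fourier transform in $t$ and apply the Cauchy--Schwarz inequality in $k$.
The first bound follows from
$\sup_\tau\sum_k\langle\tau-\lambda_k\rangle^{-2b}<\infty$. Interpolating it with
$\|w\|_{L^2_{r,t}}=\|y\|_{L^2}$ gives $\|w\|_{L^9_rL^2_t}\lesssim\|y\|_{H^{2/5}}$.
Since $r^{-3/4}\in L^{9/7}$, (a) follows.

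By \eqref{shift}, the same argument reduces (b) to a uniform bound on
$$
\sum_{k\ne l}\min(k,l)^{1/2}\,\langle\tau-\lambda_k\rangle^{-4/5}
\langle\tau-\lambda_l\rangle^{-4/5}.
$$
Let $\lambda_n$ be nearest to $\tau$. One of $k,l$ differs from $n$, and
$$
\sum_{k\ne n}k^{1/2}\langle\tau-\lambda_k\rangle^{-4/5}
\lesssim\sum_{k\ne n}|k-n|^{-11/10}\lesssim1 .\qedhere
$$
\end{proof}

\begin{lemma}\label{sieve}
Let $|I|=T_M$, $h\in L^\infty(I)$ and $\hat h(\tau)=\int_Ie^{i\tau t}h\,dt$. The
following bounds hold for all $\tau$, all $r$ and all choices of signs. A prime
means that the terms with $j=l$ or $j=k$ are omitted when the two corresponding
signs are opposite.
\begin{itemize}
\item[(a)] We have
$\sum_l\varphi_l^2|\hat h(\tau\pm\lambda_l)|^2\lesssim\ell\,\|h\|_2^2$ and
$\sum_l|\hat h(\tau\pm\lambda_l)|^2\lesssim\|h\|_2^2$. The matrix
$\varphi_l\varphi_k\hat h(\tau\pm\lambda_l\pm\lambda_k)$ has norm
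$O(\ell\,\|h\|_\infty)$.
\item[(b)] $\sum'_{j\le M,\,l}|\hat h(\tau\pm\lambda_j\pm\lambda_l)|^2
\lesssim M^\delta\|h\|_2^2$.
\item[(c)] If $|c_j|\le1$, the matrices
$T_j=\big(c_j\varphi_l\varphi_k\hat h(\tau\pm\lambda_j\pm\lambda_l\pm\lambda_k)\big)'_{lk}$,
$j\le M$, satisfy
$$
\Big\|\sum_jT_j^*T_j\Big\|+\Big\|\sum_jT_jT_j^*\Big\|
\lesssim M^\delta\,\ell\,\|h\|_\infty^2 .
$$
\end{itemize}
\end{lemma}

\begin{proof}
We use the Plancherel--P\'olya inequality: if a measure on $\R$ gives mass at most
$m_0$ to each interval of length $1/|I|$, then the integral of $|\hat h|^2$ against
it is $O(m_0|I|\,\|h\|_2^2)$.

(a) Such an interval contains $O(|I|^{-1/2})$ of the $\lambda_l$. Moreover
$\varphi_l^2\lesssim\min(1,r(\lambda_{l+1}-\lambda_l))$. So the sum of $\varphi_l^2$
over these $l$ is
$$
\lesssim1+\min(r/|I|,|I|^{-1/2})\lesssim\ell/|I| .
$$
This gives the two sums. By duality,
\begin{equation}\label{short}
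\Big\|\sum_kx_k\varphi_ke^{\pm i\lambda_kt}\Big\|_{L^2(I)}^2\lesssim\ell\,|x|^2,
\end{equation}
which gives the bound on the matrix.

(b) We must show that $O(M^{1/4+\delta})$ of the retained pairs have
$\lambda_l\pm\lambda_j$ in a given interval of length $1/|I|\asymp M^{1/4}$.

Suppose first that one such pair has $l$ larger than a sufficiently large multiple
of $M^2$. Then $l$ is unique, and there are $O(M^{1/8})$ choices of $j$.

Otherwise, $l=O(M^2)$ and $l$ ranges over an interval of length $O(M)$. By
\eqref{shift}, the nonzero integer
$$
(4l+d-3)^2\pm(4j+d-3)^2=O(M^4)
$$
takes only $O(M^{1/4})$ values. The divisor bound, in $\mathbb Z$ or in
$\mathbb Z[i]$, shows that each value is taken $O(M^\delta)$ times.

(c) Let $|x|=1$. Apply (b) to $h\sum_kx_k\varphi_ke^{\pm i\lambda_kt}$ and use
\eqref{short}. This bounds $\sum_j|T_jx|^2$, except that the entries with $j=k$ have
not been omitted. By (a), those entries contribute at most
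$$
\sum_j|x_j|^2\,\sup_{\tau'}\sum_l|\hat h(\tau'\pm\lambda_l)|^2
\lesssim|I|\,\|h\|_\infty^2 .
$$
The bound on $\sum_j|T_j^*x|^2$ follows by exchanging $k$ and $l$.
\end{proof}

\end{document}
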